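\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ww}[1]{[\![#1]\!]}
\newcommand{\WW}[1]{\Big[\!\!\Big[#1\Big]\!\!\Big]}

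\begin{document}
\title[The exact threshold of a critical long-range SHE]{The exact threshold of a critical long-range stochastic heat equation in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic heat equation on $\R^3$ with a multiplicative Gaussian noise of strength $\kappa$, white in time and with spatial covariance $|x|^{-2}$. The measure-valued solution of Mueller and Tribe exists for $\kappa\le 1/2$, the range in which second moments are finite. We prove that this range is optimal: for $\kappa>1/2$ there is no nonnegative solution, and the mollified solutions vanish in the limit. For the associated directed polymer, we show that the quenched free energy is zero exactly when $\kappa\le1/2$, and is of order $\exp(-2\pi/\sqrt{\kappa^2-1/4})$ as $\kappa\downarrow1/2$. The main step is a bound on a non-integer moment of order greater than two, which holds all the way to the $L^2$ threshold.
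\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
This paper is about the stochastic heat equation (SHE)
\begin{equation}\label{eq:she}
\partial_t u=\tfrac12\Delta u+\kappa u\dot F,\qquad u(0,\cdot)=1,\qquad x\in\R^3,
\end{equation}
where $\kappa>0$ and $\dot F$ is the centered Gaussian noise with
\[
\E\dot F(t,x)\dot F(s,y)=\delta(t-s)|x-y|^{-2}.
\]
The equation is invariant under diffusive scaling, so the value of $\kappa$ matters at every scale. In any dimension $d\ge3$, Mueller and Tribe \cite{MT} built a measure-valued solution by summing the Wiener chaos expansion. The series converges in $L^2$ exactly when $\kappa\le\frac{d-2}2$, which is the threshold in Hardy's inequality. Kuzgun and Tao \cite{KT} described the spatial averages of this solution, and recorded the solution theory beyond the $L^2$ range as an open problem \cite[Remark 1.3]{KT}.

Our first result settles this problem in dimension three. A solution is a nonnegative measure-valued process with mean at most Lebesgue measure that solves the martingale problem of \eqref{eq:she}; see Section~\ref{se:solution}. No second moment is required.

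\begin{theorem}\label{thm:main}
Equation \eqref{eq:she} has a solution if and only if $\kappa\le\frac12$. For every $\kappa\le\frac12$, including $\kappa=\frac12$, the solution given by the chaos expansion satisfies $\E u_t(A)^q<\infty$ for all $t>0$, all bounded Borel sets $A$, and all $1\le q<2.15$.
\end{theorem}

The existence statement is from \cite{MT}. The rest follows from a study of the mollified equation. For $\eps\in(0,1]$, put
\[
L=\log(1/\eps),\qquad R_\eps(x)=(\eps^2+|x|^2)^{-1}.
\]
Let $u^\eps$ solve \eqref{eq:she} with $F$ replaced by the noise $F^\eps$ with spatial covariance $R_\eps$, and write $u_t^\eps(g)=\int u^\eps(t,x)g(x)\dd x$. The next theorem shows that the transition takes place in the window $\kappa^2=\frac14+\pi^2L^{-2}+O(L^{-3})$.

\begin{theorem}\label{thm:window}
There is an absolute constant $a>0$ such that the following holds for every nonnegative Schwartz function $g$.
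\begin{enumerate}[leftmargin=*]
\item\label{it:moment} For every $1\le q<2.15$ there is $C=C(q,g)$ such that
\begin{equation}\label{eq:moment}
\|u^\eps_t(g)\|_{L^q(\Omega)}\le Ce^{t}\qquad\text{whenever }t\ge0\text{ and }\kappa^2\le\frac14+\frac{\pi^2}{(L+a)^2}.
\end{equation}
\item\label{it:extinct} Let $\eps\to0$ along a sequence, and let $\kappa=\kappa_\eps$ satisfy
\begin{equation}\label{eq:above}
L^3\Big(\kappa^2-\frac14-\frac{\pi^2}{L^2}\Big)\to+\infty .
\end{equation}
Then $u_t^\eps(g)\to0$ in probability for every $t>0$. In particular, this holds for any fixed $\kappa>\frac12$.
\end{enumerate}
\end{theorem}

By the Feynman--Kac formula, $u^1(t,0)$ has the law of the normalized partition function of a Brownian directed polymer at inverse temperature $\kappa$, in an environment with covariance $(1+|x|^2)^{-1}$. Its quenched free energy
\[
\ff(\kappa)=\lim_{t\to\infty}\tfrac1t\,\E\log u^1(t,0)\le0
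\]
exists by superadditivity \cite{RT}. We obtain both the critical point and the critical behavior of $\ff$.

\begin{theorem}\label{thm:polymer}
We have $\ff(\kappa)=0$ if and only if $\kappa\le\frac12$. Moreover, there are constants $c,C>0$ such that, for all $\kappa>\frac12$ close enough to $\frac12$,
\[
c\exp\Big(-\frac{2\pi}{\sqrt{\kappa^2-1/4}}\Big)\le-\ff(\kappa)\le C\exp\Big(-\frac{2\pi}{\sqrt{\kappa^2-1/4}}\Big).
\]
\end{theorem}

Let us explain where the difficulty lies. The blow-up of a second moment may be caused by rare events, and then it says nothing about typical behavior. This is what happens for Gaussian multiplicative chaos, which exists well beyond its $L^2$ phase \cite{Kah}. Theorem~\ref{thm:window}~part~\eqref{it:moment} rules out this scenario, because it makes $u^\eps_t(g)^2$ uniformly integrable inside the window. Everything else is deduced from it by soft arguments.

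Integer moments do not appear to give \eqref{eq:moment}. At $\kappa=\frac12$, conjugating the three-particle Schr\"odinger operator by $\prod_{i<j}|x_i-x_j|^{-1/2}$ removes the pair potentials, but leaves an attractive three-body potential $V$. A rough computation, which we do not use, shows that $V$ is on average about twice what the corresponding Hardy inequality allows. We therefore work with the exponent $p=2.15$. The conjugation is replaced by multiplication with the exponential of an independent log-correlated Gaussian field, an operation that makes sense for any real exponent. We then construct an explicit Lyapunov function, homogeneous of degree $p$, for the resulting generator.

\begin{remark}
The results are specific to $d=3$, and we make no claim for $d\ge4$. The Lyapunov inequality is a quantitative comparison between a Hardy constant and the size of $V$, so explicit constants enter its proof. They fit with little room to spare. Each numerical step is the evaluation of an explicit expression at a few stated points, and can be checked with a calculator.
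\end{remark}

We next place these results in two lines of earlier work.

\subsection{Critical stochastic heat equations}
Apart from \cite{MT,KT}, inverse-square noise has been studied by Dunlap, Hairer and Li \cite{DHL}, who treat semilinear equations with a coupling that vanishes logarithmically with the mollification scale. All of these works stay in the $L^2$ regime.

The closest analogue of Theorem~\ref{thm:window} concerns the two-dimensional SHE with white noise. There the critical window is also located by the second moment, and it produces the critical stochastic heat flow \cite{CSZ}. Berger, Caravenna and Turchi \cite{BCT} proved extinction above that window, and Berger and Nakajima \cite{BN} determined the free energy up to constants; see \cite{BC} for correlated planar environments. In two dimensions the coupling tends to zero and all integer moments stay bounded in the window. In our setting the coupling is of order one, and the main task is to obtain any moment beyond the second.

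\subsection{Directed polymers in three dimensions}
For polymers with short-range disorder in $d=3$, the free energy vanishes exactly in the weak disorder phase \cite{JL}, and the transition is of infinite order \cite{Lac25}. The critical point lies strictly above the $L^2$ threshold \cite{BT,BS}, and no formula for it is known.

Lacoin \cite{Lac11} studied Brownian polymers whose environment has correlations decaying like $|x|^{-\vartheta}$, and left the marginal case $\vartheta=2$ open. For this case Cao, Rang and Wu \cite{CRW} recently proved that the free energy vanishes for small $\kappa$ and is negative for large $\kappa$. Theorem~\ref{thm:polymer} identifies the transition point in $d=3$. It shows that, in contrast with the short-range model, this point coincides with the $L^2$ threshold.

Several ingredients below are borrowed. The link between the three-body potential and Menger curvature, through Melnikov's identity \cite{Mel}, appears in the many-particle Hardy inequalities of \cite{HHLT}. The positive definite kernels in Lemma~\ref{le:three} are used in the spirit of \cite{BV}. The change of measure and the coarse graining in Section~\ref{se:main} follow a standard scheme \cite{CV,Lac11,BCT}, and the duality argument there is a variant of the self-duality in \cite{MT}. The lower bound on $\ff$ uses Chen's convexity theorem \cite{Chen}, which has been applied to polymers in \cite{LX}.

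\section{Preliminaries}

\subsection{Solution theory}\label{se:solution}
A \emph{solution} of \eqref{eq:she} is an adapted, vaguely continuous process $\{u_t:t\ge0\}$ of nonnegative Radon measures on $\R^3$ such that:
\begin{enumerate}[leftmargin=*]
\item $u_0(\dd x)=\dd x$, and $\E u_t(f)\le\int f$ for all $t\geq0$ and $f\ge0$;
\item for every $f\in C_c^\infty(\R^3)$, the process $u_t(f)-u_0(f)-\frac12\int_0^tu_s(\Delta f)\dd s$ is a continuous local martingale with quadratic variation
\[
\kappa^2\int_0^t\iint\frac{f(x)f(y)}{|x-y|^2}\,u_s(\dd x)u_s(\dd y)\dd s.
\]
\end{enumerate}
This is the definition of \cite{MT}, with the second moment bound removed and the first moment identity relaxed to an inequality. For $\kappa\le\frac12$ the chaos expansion converges in $L^2$ and gives a solution; see \cite{MT}, and also \cite[Remark 1.3]{KT} for $\kappa=\frac12$.

The noise $F^\eps$ is obtained from $F$ by applying the Fourier multiplier $e^{-\eps|\xi|/2}$ in space. Let $G_t$ be the heat kernel of $\frac12\Delta$, and let $B$ be an independent Brownian motion, started at $x$ under $\mathrm P_x$. For a finite measure or an integrable function $g\ge0$, define
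\[
Z_t(g)=Z^{\kappa,\eps}_t(g)=\int\mathrm E_x[\mathcal E_t]\,g(\dd x),\qquad
\mathcal E_t=\exp\Big(\kappa\int_0^tF^\eps(\dd s,B_s)-\frac{\kappa^2t}{2\eps^2}\Big).
\]
Then $Z_t(g)=\int v_t$, where $v$ solves the mollified equation with $v_0=g$. By time reversal, $Z_t(g)$ has the law of $u^\eps_t(g)$. Since $R_\eps$ is smooth, the Feynman--Kac formula and Sobolev embedding show that $v_t$ is a Schwartz function if $g$ is. Its Schwartz seminorms have moments of all orders, locally uniformly in $t$. Finally, if $g_b$ is the image of $g$ under $x\mapsto bx$, then
\begin{equation}\label{eq:scaling}
Z_t^{\kappa,\eps}(g)=Z^{\kappa,b\eps}_{b^2t}(g_b)\quad\text{in law}.
\end{equation}

\subsection{Technical lemmas}\label{se:technical}
The deterministic inequalities in this subsection are used only in Section~\ref{se:moment}. Throughout the paper,
\[
p=2.15,\qquad\delta=p-2=0.15,\qquad\theta=3-p=0.85,\qquad m=0.0435,\qquad\beta=0.0535.
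\]
A nonzero measure is called \emph{regular} if it has a nonnegative Schwartz density. Given a regular probability measure $\mu$ on $\R^3$, we write $\av\cdot$ for the average over independent samples $x_1,x_2,\dots$ from $\mu$. Put $x_{ij}=x_i-x_j$, $r_{ij}=|x_{ij}|$, and $K(x)=x/|x|^2$.

Let $S_{ijk}$ and $S_{1234}$ be the sums of squared distances of the indicated points to their centroid. Thus
\[
S_{ijk}=\tfrac13(r_{ij}^2+r_{ik}^2+r_{jk}^2)=\tfrac12r_{ij}^2+\tfrac23\big|x_k-\tfrac{x_i+x_j}2\big|^2 .
\]
We abbreviate $S=S_{123}$ and $\bar x=\frac13(x_1+x_2+x_3)$. If $\varrho$ is the circumradius of the triangle $x_1x_2x_3$, then Melnikov's identity reads
\begin{equation}\label{eq:V}
V:=\frac14\sum_{\rm cyc}K(x_{12})\cdot K(x_{13})=\frac1{8\varrho^2},
\end{equation}
where the sum is over the three cyclic permutations.

For $s>0$ consider the Gaussians $w(x)=e^{-s|x-y'|^2}$, $y'\in\R^3$. We write $w_i=w(x_i)$ and $\dd_sw=(3s/\pi)^{3/2}\dd y'$. With $\mm(\dd s)=\frac m{\Gamma(1-m)}s^{-1-m}\dd s$, we have
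\begin{equation}\label{eq:subord}
\int w_1w_2w_3\,\dd_sw=e^{-sS},\qquad\int_0^\infty(1-e^{-sS})\mm(\dd s)=S^m,\qquad\int_0^\infty se^{-sS}\mm(\dd s)=mS^{m-1}.
\end{equation}

The first lemma improves the pointwise bound on $V$ after averaging.

\begin{lemma}\label{le:three}
We have $VS\le\frac38$ pointwise, and $\av{VS^m}\le0.3089\,\av{S^{m-1}}$.
\end{lemma}

\begin{proof}
Let $A_i$ be the angle of the triangle at $x_i$. Put $g_1=2x_{21}\cdot x_{31}/(3S)=1-2r_{23}^2/(3S)$, and define $g_2,g_3$ cyclically. Then $\sum g_i=1$ and $g_i\ge-\frac13$. Let $e_2,e_3$ be the elementary symmetric polynomials of the $g_i$. By Heron's formula and the law of sines,
\[
VS=\frac{1+t}3,\qquad\sin^2A_i=(1+t)(1-g_i),\qquad\text{where }t=\frac{e_3}{e_2-e_3}\in\Big[-1,\frac18\Big].
\]
This proves the first claim. Now define
\[
U_i=\Big(\frac{0.824}{1+g_i}+0.038\Big)\Big(1-\frac32\sin^2A_i\Big)+\frac{0.432\,g_i}{1+g_i}\Big(1-\frac52\sin^2A_i\Big).
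\]
Let $D=2(r_{12}^2+r_{13}^2)$ and $\zeta=2x_{21}\cdot x_{31}/D\in[-\frac12,\frac12]$. In terms of the Legendre polynomials $\mathsf P_2,\mathsf P_3$,
\[
(3S)^{m-1}U_1=D^{m-1}(1-\zeta)^{m-1}\Big[(0.862-0.824\zeta)\mathsf P_2(\cos A_1)+0.864\frac{r_{12}r_{13}}D\mathsf P_3(\cos A_1)\Big].
\]
For fixed $x_1$, the functions $\zeta$, $r_{12}r_{13}$, $\mathsf P_\ell(\cos A_1)$, and all negative powers of $D$ are positive definite kernels in $(x_2,x_3)$. The Taylor coefficients of $(1-\zeta)^{m-1}$ are positive, and each is at least $1-m$ times the preceding one. Since $0.824<0.862(1-m)$, the coefficients of $(1-\zeta)^{m-1}(0.862-0.824\zeta)$ are positive too. By the Schur product theorem, $\av{S^{m-1}U_i}\ge0$. It is therefore enough to prove the pointwise bound $8VS+\sum U_i\le\frac83-0.196<8\cdot0.3089$.

Set
\[
h=\sum_i\frac{g_i(1-g_i)}{1+g_i}=5-\sum_i\frac2{1+g_i}=\frac{3e_2+5e_3}{2+e_2+e_3}.
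\]
Substituting the formula for $\sin^2A_i$, we get
\[
8VS+\sum U_i-\big(\tfrac83-0.196\big)=\big(\tfrac83-2.586\big)t-(0.04-0.156t)h,\qquad\tfrac83-2.586=0.0806\ldots
\]
Suppose that $t\ge0$, so that all $g_i\ge0$. The inequality $h\ge4t$ is equivalent to $3e_2^2\ge e_3(8+2e_2+9e_3)$. It holds because $e_2^2\ge3e_3$, $e_2\le\frac13$ and $e_3\le\frac1{27}$. Hence $(0.04-0.156t)h\ge0.082t$, as required.

Suppose that $t<0$, say $g_1=-b$ with $0<b\le\frac13$. The inequality $h\ge\frac25t$ is equivalent to $15e_2^2+|e_3|(4-8e_2-27|e_3|)\ge0$. It holds because $g_2g_3\le(1+b)^2/4$ gives
\[
8e_2+27|e_3|\le\tfrac14(1+b)(8+3b+27b^2)\le4.
\]
Hence $(0.04-0.156t)h\ge-0.0784|t|$, which again suffices.
\end{proof}

The next two lemmas concern the four-point function
\[
T=S^{m-1}\sum_{i=1}^3(x_i-\bar x)\cdot K(x_{i4}).
\]
With $\mm'(\dd\tau)=\frac{\sin\pi m}\pi\tau^{m-1}\dd\tau$, we have for $b,b'>0$
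\begin{equation}\label{eq:q}
b^{m-1}=\int_0^\infty\frac{\mm'(\dd\tau)}{b+\tau},\qquad q(b,b'):=\frac{b^{m-1}-b'^{\,m-1}}{b'-b}=\int_0^\infty\frac{\mm'(\dd\tau)}{(b+\tau)(b'+\tau)}.
\end{equation}
The function $q$ is decreasing in each variable, and
\begin{equation}\label{eq:qbound}
(1-m)(b\wedge b')^m\le bb'q(b,b')\le(b\wedge b')^m.
\end{equation}

\begin{lemma}\label{le:four}
We have $\av T\ge\frac38\big(\frac23\big)^m\av{S_{1234}^{m-1}}+\frac43\av{Vr_{13}^2r_{23}^2\,q(S_{134},S_{234})}$.
\end{lemma}

\begin{proof}
Write $q=q(S_{134},S_{234})$ and
\[
\eta_1=\tfrac12(x_1+x_2-x_3-x_4),\quad\eta_2=\tfrac12(x_1-x_2+x_3-x_4),\quad\eta_3=\tfrac12(x_1-x_2-x_3+x_4).
\]
After relabeling, $\av T=2\av{S_{134}^{m-1}(x_1-\frac{x_3+x_4}2)\cdot K(x_{12})}$. Since $S_{134}-S_{234}=\frac43x_{12}\cdot\eta_1$, the symmetrization of this integrand in $x_1,x_2$ is
\begin{equation}\label{eq:Tsym}
\tfrac12\big(S_{134}^{m-1}+S_{234}^{m-1}\big)-\tfrac43\,q\,(x_{12}\cdot\eta_1)^2/r_{12}^2 .
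\end{equation}
For $j=3,4$ let $d_j$ be the component of $x_{j1}$ orthogonal to $x_{12}$. The corresponding component of $\eta_1$ is $-\frac12(d_3+d_4)$, so
\[
\av T=\av{S_{134}^{m-1}-\tfrac43q|\eta_1|^2}+\tfrac23\av{q|d_3|^2}+\tfrac23\av{q\,d_3\cdot d_4}.
\]
By \eqref{eq:subord} and \eqref{eq:q}, $q$ is a positive definite kernel in $(x_3,x_4)$, so the last term is nonnegative. Also $|d_3|=r_{13}r_{23}/(2\varrho)$, so the middle term equals $\frac43\av{Vr_{13}^2r_{23}^2q}$. By \eqref{eq:q}, it remains to prove for each $\tau>0$ that the full symmetrization $\Sigma$ of
\[
\frac1{S_{134}+\tau}-\frac43\frac{|\eta_1|^2}{(S_{134}+\tau)(S_{234}+\tau)}
\]
is at least $\frac38(S_{1234}+\frac32\tau)^{-1}$.

By homogeneity we may assume $S_{1234}+\frac32\tau=1$. Put $n_i=|\eta_i|^2+\tau/2$, so that $\sum n_i=1$. Put $g_1=\eta_2\cdot\eta_3$, define $g_2,g_3$ cyclically, and let $G=\sum g_i^2$. The four numbers $s_l=\frac32(S_{ijk}+\tau)$, $\{i,j,k,l\}=\{1,2,3,4\}$, are
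\[
s_{1},s_2=1-g_1\mp(g_2+g_3),\qquad s_3,s_4=1+g_1\mp(g_2-g_3).
\]
They satisfy $s_1s_2+s_3s_4=2(1-G+2g_1^2)$, with analogous identities for the other two pairings, and
\[
\sum_{i<j<k}s_is_js_k=4-4G-8g_1g_2g_3,\qquad s_1s_2s_3s_4=(1-G)^2-8g_1g_2g_3-4\sum_{i<j}g_i^2g_j^2 .
\]
Using $|\eta_i|^2\le n_i$, we obtain
\[
\Sigma\ge\frac38+\frac{\Upsilon}{2s_1s_2s_3s_4},\qquad\Upsilon=\frac14(1-G)(1+3G)+3\sum_{i<j}g_i^2g_j^2-4\sum_in_ig_i^2 .
\]
Now $\Upsilon$ is concave in each $g_i^2$, and $0\le g_i^2\le n_jn_k$ for $\{i,j,k\}=\{1,2,3\}$. So it is enough to check that $\Upsilon\ge0$ at the vertices of this box. Let $\Pi=n_1n_2n_3\le\frac1{27}$.

If at most two coordinates of the vertex are nonzero, then $G\le\frac14$, and the first term of $\Upsilon$ is at least $\frac14$. With at most one nonzero coordinate, we subtract at most $4\Pi<\frac14$. With two, we subtract $8\Pi\le\min(2G,\frac8{27})$. This is at most $\frac14$ if $G\le\frac18$, while for $G\ge\frac18$ the first term exceeds $0.3>\frac8{27}$. With three nonzero coordinates, $9\Pi\le G\le\frac13$, and
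\[
\Upsilon=\tfrac14(1-G)(1+3G)-9\Pi\ge\tfrac14(1-3G)(1+G)\ge0.\qedhere
\]
\end{proof}

\begin{lemma}\label{le:absorb}
For $i,j\le3$ let $\tilde S_{ij}=S_{ij4}+S/75$, and let
\[
E=\sum_{1\le i<j\le3}\big(\tilde S_{ij}^m-\tfrac12\tilde S_{ii}^m-\tfrac12\tilde S_{jj}^m\big).
\]
Then $0.207\av{VE}\le\theta m\av T$.
\end{lemma}

\begin{proof}
All sums are over $1\le i<j\le3$. Let $\tilde S_-$ and $\tilde S_+$ be the smallest and the largest of the three $\tilde S_{ij}$, and put
\[
Y=S/S_{1234},\qquad z_{ij}=\frac{2r_{ij}^2}{3\tilde S_{ij}}.
\]

\emph{Step 1: an upper bound on $E$.} We have $\frac23r_{i4}r_{j4}\ge\frac23|x_{i4}\cdot x_{j4}|=|S_{ij4}-\frac23r_{ij}^2|$ and $S\ge\frac12r_{ij}^2$. Therefore
\[
\tilde S_{ii}\tilde S_{jj}\ge\big(\tilde S_{ij}-\tfrac23r_{ij}^2\big)^2+\tfrac2{225}Sr_{ij}^2\ge\tilde S_{ij}^2\big[(1-z_{ij})^2+0.01z_{ij}^2\big].
\]
Since $1-b^m\le-m\log b$, it follows that $E\le m\sum\tilde S_{ij}^m\,\ell(z_{ij})$, where $\ell(z)=-\frac12\log[(1-z)^2+0.01z^2]$. We claim that for $z\geq0$,
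\begin{equation}\label{eq:ell}
\ell(z)\le\ell_1(z)+1.59z^2,\qquad\ell_1(z):=z\1_{z\le2/9}+\tfrac89z\1_{z>2/9}.
\end{equation}
For $z\le0.85$ use $\ell(z)\le-\log(1-z)$. This is at most $z+z^2$ when $z\le\frac29$. On $[\frac29,0.85]$ the function $z^{-2}(-\log(1-z)-\frac89z)$ is convex, and it is below $1.581$ at both endpoints. For $z\ge0.85$, the right side of \eqref{eq:ell} lies above its tangent at $0.9$. This tangent exceeds $1.90$ at $0.85$ and $2.31$ at $0.96$. On $[0.85,0.96]$, the Cauchy--Schwarz inequality bounds $\ell(z)$ by the convex function $-\log(0.6-0.52z)$, whose values at the endpoints are below $1.85$ and $2.30$. For $z\ge0.96$ use $\ell\le\frac12\log101<2.31$. This proves \eqref{eq:ell}.

Next we show that $\sum\ell_1(z_{ij})\le4Y$. Let $b,b'$ be the positions of $x_3,x_4$ relative to the midpoint of $x_1x_2$, and let $h=\frac12r_{12}^2$. Then $S_{1234}=h+|b|^2+|b'|^2-\frac14|b+b'|^2$. Hence
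\[
S_{1234}\le\tfrac32(S+S_{124}),\qquad\tfrac94SS_{124}-r_{12}^2S_{1234}=\tfrac14h^2+h\,b\cdot b'+|b|^2|b'|^2\ge0.
\]
If $Y\le\frac16$, the first inequality gives $S_{ij4}\ge\frac12S_{1234}$, so $\sum z_{ij}\le4Y$. If $Y>\frac16$, the second gives $z_{ij}\le\frac32Y$, so $\ell_1(z_{ij})\le\frac43Y$ for each pair. As $\tilde S_+\le\frac{76}{75}S_{1234}$, we conclude that
\begin{equation}\label{eq:Ebound}
0.207\,E\le m\Big(0.829\,S_{1234}^mY+0.3292\,\tilde S_+^m\sum z_{ij}^2\Big).
\end{equation}

\emph{Step 2: a lower bound on $\av T$.} Let $\hat x_i=(x_{i4},\sqrt{S/50})\in\R^4$. Then $z_{ij}=2D_{ij}^2/(1+D_{ij}^2)$, where
\[
D_{ij}^2=1-\frac{2\hat x_i\cdot\hat x_j}{|\hat x_i|^2+|\hat x_j|^2}.
\]
The last fraction is a positive definite kernel with unit diagonal, so the $D_{ij}$ satisfy the triangle inequality. By concavity of $D\mapsto D/\sqrt{1+D^2}$, so do the $\sqrt{z_{ij}}$. Heron's formula then gives $\sum_{\rm cyc}z_{13}z_{23}\ge\frac12\sum z_{ij}^2$.

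Moving one point of a triple by a distance $r$ changes $\sqrt{S_{ijk}}$ by at most $\sqrt{2/3}\,r$. Thus $\tilde S_+^{1/2}\le\tilde S_-^{1/2}+(4S/3)^{1/2}\le11\tilde S_-^{1/2}$. Together with \eqref{eq:qbound}, this yields
\[
\frac49\sum_{\rm cyc}r_{13}^2r_{23}^2\,q(S_{134},S_{234})\ge(1-m)\tilde S_-^m\sum_{\rm cyc}z_{13}z_{23}\ge\frac{1-m}{2\cdot121^m}\,\tilde S_+^m\sum z_{ij}^2 .
\]
Now $\theta(2/3)^m>0.835$ and $\theta(1-m)/(2\cdot121^m)>0.3299$. By Lemma~\ref{le:four} and $VS\le\frac38$,
\[
\theta\av T\ge\Big\langle V\Big(0.835\,S_{1234}^mY+0.3299\,\tilde S_+^m\sum z_{ij}^2\Big)\Big\rangle.
\]
Comparing with \eqref{eq:Ebound} finishes the proof.
\end{proof}

For the last two lemmas, set
\[
a_2=\frac{\theta(1+\theta)}2=0.78625,\qquad a_3=\frac{\theta(1+\theta)(2+\theta)}6=0.7469375,
\]
\[
P(\xi)=1-3\theta\xi+3a_2\xi^2-a_3\xi^3,\qquad P(1)=\binom p3=0.0618125,\qquad C_0=P(1)+0.15.
\]

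\begin{lemma}\label{le:cubic}
Let $w_1,w_2,w_3,h>0$ and $\chi\in[0,1]$. Let $e_1,e_2,e_3$ be the elementary symmetric polynomials of the $w_i$, and put $\bar w=e_3^{1/3}$ and $\xi=h/\bar w$. Then $\mathcal P:=e_3-\theta he_2+a_2h^2e_1-a_3h^3$ satisfies
\begin{multline*}
\mathcal P\le\bar w^3\big[C_0\xi^{-\theta}-0.15+0.0022(\xi-1)+0.1046(\xi-1)_+\big]\\
+0.207\chi^2h(e_1^2-3e_2)+(1-\chi)a_2h^2e_1 .
\end{multline*}
\end{lemma}

\begin{proof}
Let $b=a_2^2/(4a_3)<0.207$, $\xi_1=3a_2/(2a_3)>1$, and $\hat P(\xi)=P(\xi)+a_3\xi(\xi-\xi_1)_+^2$. We first prove the inequality with $\hat P(\xi)$ in place of the square bracket. We have
\[
\mathcal P-(1-\chi)a_2h^2e_1=e_3-\theta he_2+hf(\chi e_1),\qquad f(e):=a_2he-a_3h^2=be^2-a_3(h-\xi_1e/3)^2 .
\]
Recall that $e_1^2\ge3e_2\ge9\bar w^2$. If $\chi e_1\le3\bar w$, then $f(\chi e_1)\le f(3\bar w)$, and the expression is at most $\bar w^3P(\xi)$. Otherwise,
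\begin{align*}
f(\chi e_1)&\le b\chi^2e_1^2-a_3(\xi_1\bar w-h)_+^2\\
&\le f(3\bar w)+a_3(h-\xi_1\bar w)_+^2+b\chi^2(e_1^2-3e_2)+3b(e_2-3\bar w^2),
\end{align*}
and the claim follows because $3b\le\theta$.

It remains to bound $\hat P$ by the bracket. Let $D(\xi)=C_0\xi^{-\theta}-0.15+0.0022(\xi-1)-\hat P(\xi)$. Then
\[
D(1)=0,\quad D'(1)=-0.10452\ldots,\quad D(0.38)=0.000116\ldots,\quad D'(0.38)=0.00474\ldots
\]
On $(0,1]$ the fourth derivative of $D$ is positive. So $D$ lies above its cubic Hermite interpolant at the nodes $0.38$ and $1$. This interpolant is $(1-\xi)[q_0+q_1(\xi-0.38)+q_2(\xi-0.38)^2]$, with $q_0>0.00018$, $0<q_1<0.008$ and $q_2>0.25$. Since $q_1^2<4q_0q_2$, we get $D\ge0$ on $(0,1]$.

On $[1,\infty)$ the function $D$ is convex. Indeed $D''(1)>0.09$, $D'''>3$ on $[1,\xi_1)$, and $\hat P$ is $C^1$ and affine beyond $\xi_1$. Hence $D(\xi)\ge-0.1046(\xi-1)$ there.
\end{proof}

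\begin{lemma}\label{le:J}
Let $\bar w=(w_1w_2w_3)^{1/3}$ and $\bar S=\frac23(S+|x_4-\bar x|^2)$. Then $\int\bar w^2w_4\,\dd_sw=e^{-s\bar S}$, and
\[
\int_0^\infty\!\!\int\bar w^2(w_4-\bar w)_+\,\dd_sw\,\mm(\dd s)\le0.482\,m\,\bar S^m.
\]
\end{lemma}

\begin{proof}
We have $\bar w=e^{-sS/3}w(\bar x)$, which gives the first claim. Put $t=s\bar S$, $b=2S/(3\bar S)$ and $b'=1-b$. By continuity we may assume $b,b'>0$. Under the probability measures proportional to $\bar w^2w_4\,\dd_sw$ and to $\bar w^3\dd_sw$, the variable $X=\log(w_4/\bar w)$ is Gaussian with variance $b't$. Its means are $(b-b')t/2$ and $(b-3b')t/2$ respectively. With $\mathcal N$ the standard normal distribution function, the inner integral is therefore
\[
J(t)=e^{-t}\mathcal N\Big(\frac{b-b'}{2\sqrt{b'}}\sqrt t\Big)-e^{-3bt/2}\mathcal N\Big(\frac{b-3b'}{2\sqrt{b'}}\sqrt t\Big).
\]
Differentiation in $\gamma$, together with Frullani's integral at $\gamma=0$, shows that
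\[
\int_0^\infty\Big(e^{-\alpha t}\mathcal N(\gamma\sqrt t)-\tfrac12e^{-t/2}\Big)\frac{\dd t}t=-\log\big(\sqrt{\gamma^2+2\alpha}-\gamma\big).
\]
For the two terms of $J$, the argument of the logarithm is $2\sqrt{b'}$ and $3\sqrt{b'}$. Hence $\int_0^\infty J(t)\dd t/t=\log\frac32$. Moreover, $1-e^{-X}\le X$ gives
\[
0\le J(t)\le e^{-t}\Big(\frac{bt}2+\sqrt{\frac{b't}{2\pi}}\Big)\le e^{-t}\sqrt{\frac t{2\pi}}\sqrt{1+\frac{\pi t}2}\le0.4\sqrt t.
\]
So $\int_0^\infty t^{-1-m}J\,\dd t\le\log\frac32+0.4\int_0^1(t^{-m}-1)t^{-1/2}\dd t<0.482$. We conclude using $\Gamma(1-m)\ge1$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:window} and \ref{thm:polymer}}\label{se:main}

In this section we assume Theorem~\ref{thm:window}~part~\eqref{it:moment}, whose proof is given in Section~\ref{se:moment}, and deduce all the other statements.

\subsection{Extinction}
Fix a radial probability density $g\in C_c^\infty(\R^3)$, and put
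\[
\kappa_0^2=\frac14+\frac{\pi^2}{(L+2a)^2},\qquad\kappa_1^2=\frac14+\frac{\pi^2}{(L+a)^2}.
\]
The difference $\kappa_1^2-\kappa_0^2$ is of order $L^{-3}$. We first show that it changes the second moment by an amount of order one.

\begin{lemma}\label{le:sensitive}
There are $t_0,c>0$ such that $\E Z_{t_0}^{\kappa_1,\eps}(g)^2-\E Z_{t_0}^{\kappa_0,\eps}(g)^2\ge c$ for all small $\eps$.
\end{lemma}

\begin{proof}
Let $D(t)$ be this difference at time $t$. Let $X$ be the diffusion with generator $\Delta$ and initial density $g*g$, and let $I_t=\int_0^tR_\eps(X_s)\dd s$. Then $D(t)=\mathrm E[e^{\kappa_1^2I_t}-e^{\kappa_0^2I_t}]$. So $D$ is nondecreasing, and $D(t)\le Ce^{2t}$ by \eqref{eq:moment}. It is thus enough to bound $\int_0^\infty e^{-\zeta t}D(t)\dd t$ from below for $\zeta=e^2$.

Let $\mathcal H=\Delta+\kappa_0^2R_\eps$ and $f=\int_0^\infty e^{-\zeta t}e^{t\mathcal H}(g*g)\dd t$. By \eqref{eq:moment}, $f$ is integrable. It is radial, it satisfies $(\mathcal H-\zeta)f=-g*g\le0$, and $f\ge(\zeta-\Delta)^{-1}(g*g)\ge c$ on the unit ball. We have $D(t)\ge(\kappa_1^2-\kappa_0^2)\mathrm E[I_te^{\kappa_0^2I_t}]$. The Markov property and the boundedness of $g*g$ then give
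\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-\zeta t}D(t)\dd t\ge cL^{-3}\int_{\R^3}R_\eps f^2 .
\end{equation}

Write $r=\eps e^s$ for the radius, $y(s)=r^{1/2}f(r)$, and $L'=L-1$. With $\omega=\pi/(L+2a)$, we have
\[
y''+(\omega^2-b)y\le0,\qquad b(s):=e^{-2s}+e^{-2(L'-s)}.
\]
On $[1,L'-1]$, where $b\le\frac12$, consider
\[
\underline y(s)=\omega^{-1}\sin(\omega(s-2))+e^{-s}+(4a+8)e^{-(L'-s)}.
\]
The first term is at most $\min(s,L'-s+2a+3)$. It follows that $\underline y''+(\omega^2-b)\underline y\ge0$. Hence $(y^2(\underline y/y)')'\ge0$ wherever $\underline y>0$, and the positive part of $\underline y/y$ is maximal at an endpoint. For large $L$ we have $\underline y(1)<0$, $\underline y(L'-1)\le C$ and $y(L'-1)\ge c$. So $y\ge c\underline y\ge c'L$ on $[L/3,2L/3]$. Thus $\int R_\eps f^2\ge c\int_{L/3}^{2L/3}y^2\dd s\ge c'L^3$, and \eqref{eq:laplace} completes the proof.
\end{proof}

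The following uniform statement implies Theorem~\ref{thm:window}~part~\eqref{it:extinct}, since $\E Z_t(f)=\int f$ allows us to discard the tails of a test function.

\begin{proposition}\label{prop:extinct}
Assume \eqref{eq:above}. For every $t>0$ and every bounded set $A\subset\R^3$, we have $\sup_\pi\E Z_t(\pi)^{1/2}\to0$, where the supremum is over probability measures $\pi$ on $A$.
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed part of the mean escapes.} Let $n=\lfloor(\kappa^2-\kappa_0^2)/(\kappa_1^2-\kappa_0^2)\rfloor$. By \eqref{eq:above}, $n\to\infty$. We realize the noise as
\[
\kappa F^\eps=\kappa_0F_0+(\kappa_1^2-\kappa_0^2)^{1/2}(F_1+\dots+F_n)+\kappa'F_{n+1},
\]
with independent copies $F_i$ of $F^\eps$ and a suitable $\kappa'\geq0$. For an integrable random variable $X$ and $1\le i\le n$, put
\[
\Pi_iX=\E[X\mid F_0,F_i]-\E[X\mid F_0].
\]
On $L^2$ these are mutually orthogonal projections.

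Let $Z=Z_{t_0}(g)$. The two conditional expectations in $\Pi_iZ$ are partition functions with couplings $\kappa_1$ and $\kappa_0$. So $\|\Pi_iZ\|_2\ge c$ by Lemma~\ref{le:sensitive}, while $\|\Pi_iZ\|_{2.1}\le C$ by \eqref{eq:moment}. H\"older's inequality gives $\|\Pi_iZ\|_1\ge c_1>0$ for every $i$. On the other hand, by orthogonality, some $i$ satisfies $\|\Pi_i(Z\wedge n^{1/4})\|_2\le n^{-1/4}$. Hence $c_1\le n^{-1/4}+2\E(Z-n^{1/4})_+$. The event $\mathcal A=\{Z>n^{1/4}\}$, which depends only on $F^\eps$ during $[0,t_0]$, therefore satisfies
\begin{equation}\label{eq:escape}
\Prob(\mathcal A)\to0,\qquad\liminf\E[Z_{t_0}(g)\1_{\mathcal A}]\ge c_1/2.
\end{equation}

\emph{Step 2: iteration in time.} Fix an integer $J$, and let $s_j=j(t_0+1)$. Let $\Q_x$ be the law of $(B,F^\eps)$ with density $\mathcal E_{s_J}$ with respect to $\mathrm P_x\otimes\Prob$. For $y\in\mathbb Z^3$, let $\mathcal A_{j,y}$ be the translate of $\mathcal A$ by $(s_j+1,y)$ in space-time. Let $y_j$ be the lattice point nearest to $B_{s_j}$. We have $G_1(\cdot-z)\ge cg$ for $|z|\le1$. By \eqref{eq:escape}, for small $\eps$, the conditional $\Q_x$-probability of $\mathcal A_{j,y_j}$ given the path and the noise up to time $s_j$ is at least some $c_2>0$. The constants $t_0$ and $c_2$ depend neither on $J$ nor on the sequence $(\kappa,\eps)$.

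Let $\mathcal A'$ be the union of the $\mathcal A_{j,y}$ over $j<J$ and $|y|\le R$. Then $\Prob(\mathcal A')\to0$, and
\[
\Q_x(\mathcal A'^c)\le(1-c_2)^J+\mathrm P_x\big(\max_{j<J}|y_j|>R\big).
\]
By the Cauchy--Schwarz inequality on $\mathcal A'$ and on its complement,
\[
\E Z_{s_J}(\pi)^{1/2}\le\Prob(\mathcal A')^{1/2}+\sup_{x\in A}\Q_x(\mathcal A'^c)^{1/2}.
\]
Letting $\eps\to0$ and then $R\to\infty$, we get $\limsup\sup_\pi\E Z_{s_J}(\pi)^{1/2}\le(1-c_2)^{J/2}$ for every bounded $A$.

Condition \eqref{eq:above} is unchanged when $\eps$ is multiplied by a constant. By \eqref{eq:scaling} with $b^2=s_J/t$, the same bound holds at time $t$. Now let $J\to\infty$.
\end{proof}

\subsection{Nonexistence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\kappa\le\frac12$, dominated convergence in the Fourier representation of the chaos expansion gives $u^\eps_t(g)\to u_t(g)$ in $L^2$ for $g\in C_c^\infty$. The moment bound then follows from \eqref{eq:moment} and Fatou's lemma.

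Now let $\kappa>\frac12$, and suppose that $u$ is a solution. Let $v$ solve the mollified equation, independently of $u$, with $v_0=g$ a probability density in $C_c^\infty$. Put $\psi(x)=1-e^{-x}$, $X=u_s(v_{s'})$, and
\begin{align*}
\Upsilon(s,s')&=\E\psi(X),\\
D(s,s')&=\frac12\E\Big[\psi'(X)u_s(\Delta v_{s'})+\kappa^2\psi''(X)\iint R_\eps(x-y)v_{s'}(x)v_{s'}(y)u_s(\dd x)u_s(\dd y)\Big].
\end{align*}
The expression in brackets is bounded in absolute value by $u_s(|\Delta v_{s'}|)+\kappa^2\eps^{-2}$. So $D$ is locally bounded. It\^o's formula, applied first to $v$ and then to $u$, gives
\[
\Upsilon(s,s')-\Upsilon(s,0)=\int_0^{s'}D(s,r)\dd r,\qquad\Upsilon(s,s')-\Upsilon(0,s')\le\int_0^sD(r,s')\dd r.
\]
The inequality uses $\psi''\le0$ and $R_\eps(x)\le|x|^{-2}$. It is first obtained for compactly supported test functions and up to localizing stopping times. Both restrictions are removed by dominated convergence, using $\E u_r\le\dd x$.

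Integrate the two relations along the segment $s+s'=t$. Both right sides become the integral of $D$ over the same triangle. Hence
\[
\int_0^t\E\psi(u_s(g))\dd s\le\int_0^t\E\psi\big(Z_s^{\kappa,\eps}(g)\big)\dd s.
\]
By Proposition~\ref{prop:extinct}, the right side tends to zero with $\eps$. So almost surely $u_s(g)=0$ for almost every $s$. This contradicts the continuity of $u$ and $u_0(g)=1$.
\end{proof}

\subsection{Free energy}

\begin{proof}[Proof of Theorem~\ref{thm:polymer}]
By \eqref{eq:scaling}, $\ff(\kappa)=\eps^2\lim_{t}t^{-1}\E\log Z_t^{\kappa,\eps}(\delta_0)$ for every $\eps$. For $\kappa>\frac12$ write $\omega=\sqrt{\kappa^2-1/4}$.

\emph{Lower bound.} We use \cite[Theorem 1]{Chen}: if $X$ is a convex function of a standard Gaussian vector with $\E e^{qX}<\infty$ for all $q>0$, then $q\mapsto q^{-1}\log\E e^{qX}$ is convex on $\R$, with value $\E X$ at $q=0$. Take for $X$ the logarithm of the conditional expectation of $Z_t(\delta_0)$ given finitely many Gaussian coordinates of the noise. It is convex by H\"older's inequality. Comparing $q=0,1,2$ and letting the number of coordinates grow, we get
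\[
\E\log Z_t(\delta_0)\ge-\tfrac12\log\E Z_t(\delta_0)^2.
\]
Also $\E Z_{t+1}(\delta_0)^2\le e^{\kappa^2/\eps^2}\E Z_t(G_1)^2$. Thus $\ff(\kappa)\ge-\eps^2$ whenever \eqref{eq:moment} applies. For $\kappa\le\frac12$ it applies to every $\eps$, so $\ff(\kappa)=0$. For small $\omega>0$ we take $L=\pi/\omega-a$, and find $\ff(\kappa)\ge-e^{2a}e^{-2\pi/\omega}$.

\emph{Upper bound.} Assume \eqref{eq:above}, and partition $\R^3$ into unit cubes $Q_y$, $y\in\mathbb Z^3$, centered at the lattice points. Let $b_y$ be the supremum of $\E(\int_{Q_y}v_1)^{1/2}$ over initial probability measures on $Q_0$. Each $b_y$ tends to zero by Proposition~\ref{prop:extinct}, and $b_y^2\le\sup_{x\in Q_0}\mathrm P_x(B_1\in Q_y)$. So eventually $\sum_yb_y\le e^{-1}$. Decompose $Z_j(\delta_0)$ according to the cubes visited at times $1,\dots,j$. By subadditivity of the square root and independence in time,
\[
\E Z_j(\delta_0)^{1/2}\le\Big(\sum_yb_y\Big)^j\le e^{-j}.
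\]
By Jensen's inequality,
\begin{equation}\label{eq:fupper}
\ff(\kappa)\le-2\eps^2\quad\text{eventually, along any sequence satisfying \eqref{eq:above}}.
\end{equation}
In particular $\ff(\kappa)<0$ for every $\kappa>\frac12$.

Finally, suppose that $e^{2\pi/\omega_n}\ff(\kappa_n)\to0$ for some $\kappa_n\downarrow\frac12$. Choose $L_n=\pi/\omega_n+d_n$, where $d_n\to\infty$ so slowly that $\eps_n^{-2}\ff(\kappa_n)\to0$. Then $L_n^3(\omega_n^2-\pi^2L_n^{-2})\ge2\pi^2d_n\to\infty$, which contradicts \eqref{eq:fupper}.
\end{proof}

\section{Proof of the moment bound}\label{se:moment}

We now prove Theorem~\ref{thm:window}~part~\eqref{it:moment}. Let $M$ be a regular measure. For $\lambda>0$ and $y\in\R^3$, we look at $M$ through a Gaussian window:
\[
\phi(x)=e^{-\lambda|x-y|^2},\qquad N=\phi M,\qquad\mu=N/N(1),
\]
where $N(1)$ is the total mass of $N$. From now on, $\av\cdot$ refers to this $\mu$. For a quantity $X$ depending on the window, put
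\[
\ww X=\int_0^\infty\!\!\int_{\R^3}N(1)^p\,X\,\lambda^{\beta+1/2}\,\dd y\,\dd\lambda .
\]
Our Lyapunov function is
\begin{equation}\label{eq:Phi}
\Phi(M)=\ww{1-0.535\av{(\lambda S)^m}}.
\end{equation}
It is homogeneous of degree $p$ in $M$.

For a function $\Psi$ of $M$, let $\Psi'(x_1)$, $\Psi''(x_1,x_2)$ and $\Psi'''(x_1,x_2,x_3)$ be its variational derivatives. For a radial function $k$, define $V_k=\sum_{\rm cyc}\nabla k(x_{12})\cdot\nabla k(x_{13})$ and
\begin{equation}\label{eq:G}
\cG_k\Psi=\frac12\int\Delta\Psi'\,\dd M+\iint\nabla k(x_{12})\cdot\nabla_{x_1}\Psi''\,\dd M^{\otimes2}+\frac16\iiint V_k\Psi'''\,\dd M^{\otimes3}.
\end{equation}
This operator arises when the solution is multiplied by the exponential of a Gaussian field with covariance $k$; see \eqref{eq:ito}. On $\Phi$, all derivatives and $\cG_k$ act under the integral over windows. We use functions $k$ of the form
\begin{equation}\label{eq:k}
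\nabla k(x)=-\big(\tfrac12+\nu(\log|x|)\big)K(x),\qquad|\nu|+|\nu'|+|\nu''|\le\nu_0.
\end{equation}
When $\nu=0$ we write $\cG$ for $\cG_k$, and then $V_k=V$ by \eqref{eq:V}. The moment bound rests on the following two results.

\begin{proposition}\label{prop:drift}
There is $\nu_0\in(0,0.1)$ such that $\cG_k\Phi(M)\le0$ for every $k$ as in \eqref{eq:k} and every regular $M$.
\end{proposition}

\begin{proposition}\label{prop:positive}
For every regular $M$, we have $0.4\ww1\le\Phi\le\ww1$, and $\Phi''(x_1,x_2)\ge0$ for all $x_1\ne x_2$.
\end{proposition}

\begin{remark}
The term $\ww1$ is the analogue, for a non-integer number $p$ of particles, of a radial Hardy supersolution. Its drift consists of a negative Hardy term and a positive term $\binom p3\ww{\av V}$. A small isolated cluster of mass contributes to the positive term in all the larger windows that contain it. The second term of \eqref{eq:Phi} compensates for this, because such a cluster must spread.
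\end{remark}

\subsection{Notations and auxiliary lemmas}
Let $W=\sum_{i=1}^6(1+\lambda|x_i-y|^2)$, so that $\lambda S_{ijk}\le W$ for distinct $i,j,k\le6$.

\begin{lemma}\label{le:dominate}
For every measurable $f\ge0$,
\[
\ww{\av{f(x_{12})(\lambda+r_{12}^{-2})W^2}}\le CM(1)^\delta\iint f(x_{12})r_{12}^{-2-2\beta}\,\dd M^{\otimes2}.
\]
\end{lemma}

\begin{proof}
By Jensen's inequality,
\[
N(1)^\delta\av{(1+\lambda|x_3-y|^2)^2}\le\Big(\int(1+\lambda|x-y|^2)^{2/\delta}\phi\,\dd M\Big)^\delta\le CM(1)^\delta.
\]
It remains to integrate $(\lambda+r_{12}^{-2})(1+\lambda|x_1-y|^2+\lambda|x_2-y|^2)^2\phi(x_1)\phi(x_2)$ over the windows. By scaling, the result is $Cr_{12}^{-2-2\beta}$.
\end{proof}

Every term of $\cG_k\Phi$ is dominated by the left side of Lemma~\ref{le:dominate} with $f=1$, which is finite. The choice $f(x)=|x|^2$ dominates $\Phi$ itself. This justifies the integrations by parts in $\lambda$ and $y$ below.

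\begin{lemma}\label{le:windows}
Let $j\in\{0,1\}$. Then
\begin{equation}\label{eq:virial}
\ww{\lambda^{j+1}\av{|x_1-y|^2}}=\frac{\beta+j+3/2}p\ww{\lambda^j},\qquad\ww{\lambda^{j+1}\av S}=\frac{2(\beta+j)}{p-1}\ww{\lambda^j}.
\end{equation}
Moreover, let $X(\mu)\ge0$ be a function of $\mu$, let $\sigma>0$, and take $s=\sigma\lambda$. Then
\begin{equation}\label{eq:nested}
\WW{\lambda^j\Big(\frac p3\Big)^{3/2}\int\mu(w)^pX\Big(\frac{w\mu}{\mu(w)}\Big)\dd_sw}=(1+\sigma)^{-\beta-j}\ww{\lambda^jX(\mu)}.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is an integration by parts in $\lambda$. Integrating $\Delta_yN(1)^p$ over $y$ gives
\[
\ww{\lambda^{j+1}\big(\av{|x_1-y|^2}+(p-1)|\av{x_1}-y|^2\big)}=\tfrac32\ww{\lambda^j}.
\]
Since $\frac12\av S=\av{|x_1-y|^2}-|\av{x_1}-y|^2$, the second identity follows.

For \eqref{eq:nested}, note that $\phi w$ equals $\exp(-\frac{\lambda s}{\lambda+s}|y-y'|^2)$ times the window with parameters $\lambda+s$ and $(\lambda y+sy')/(\lambda+s)$. The $p$-th power of this prefactor, integrated over $y-y'$ and multiplied by $\lambda^{3/2}(ps/\pi)^{3/2}$, equals $(\lambda+s)^{3/2}$. It remains to take $(1+\sigma)\lambda$ as the new variable.
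\end{proof}

The next lemma allows us to apply \eqref{eq:nested} to the main term of Lemma~\ref{le:cubic}. Let $\rho=\frac{2p}{3(p-1)}=1.2463\ldots$

\begin{lemma}\label{le:jensen}
For all $x_1,x_2,x_3$ and $s>0$, with $\bar w=(w_1w_2w_3)^{1/3}$,
\[
\int\bar w^{3+\theta}\mu(w)^{-\theta}\,\dd_sw\le\Big(\frac p3\Big)^{3/2}\int w_1w_2w_3\,\mu(w)^{-\theta}\,\dd_{\rho s}w.
\]
\end{lemma}

\begin{proof}
Assume $\bar x=0$, and let $f_s(\zeta)=\int e^{-s|x|^2+\zeta\cdot x}\mu(\dd x)$. The two sides are
\[
e^{-(1+\theta/3)sS}\,\mathrm Ef_s(\zeta)^{-\theta}\qquad\text{and}\qquad e^{-\rho sS}\,\mathrm Ef_{\rho s}(\zeta')^{-\theta},
\]
where $\zeta,\zeta'$ are centered Gaussian vectors with covariances $\frac{2s}3I$ and $\frac{2\rho s}pI$. By the choice of $\rho$, we can write $\zeta'=\zeta+\zeta''$, with $\zeta''$ independent of $\zeta$ and of covariance $2(\rho-1)sI$. Then $\mathrm E[f_{\rho s}(\zeta')\mid\zeta]=f_s(\zeta)$. The claim follows from Jensen's inequality and $\rho\le1+\theta/3$.
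\end{proof}

\subsection{Proof of Proposition~\ref{prop:drift}}

\emph{Step 1: computation of $\cG\Phi$.} For $j\in\{0,m\}$ let $\Psi_j(N)=N(1)^{-\theta}\iiint S^j\dd N^{\otimes3}=N(1)^p\av{S^j}$. This function has degree $p$ in $N$, and degree $2j$ under dilations of space about any point. Consequently
\[
\int\Psi_j'\,\dd N=p\Psi_j,\qquad\iint\Psi_j''\,\dd N^{\otimes2}=p(p-1)\Psi_j,\qquad\int(x-y)\cdot\nabla\Psi_j'\,\dd N=2j\Psi_j.
\]
We also have $\frac12\Delta\phi=-2\lambda^2\partial_\lambda\phi-3\lambda\phi$ and $K(x_{12})\cdot(\nabla\log\phi(x_1)-\nabla\log\phi(x_2))=-2\lambda$. Applying \eqref{eq:G} to $M\mapsto\Psi_j(\phi M)$, we therefore find
\[
\cG[\Psi_j(\phi M)]=(\cG\Psi_j)(N)-2\lambda^2\partial_\lambda[\Psi_j(N)]-\lambda\big(3p+4j-\tfrac12p(p-1)\big)\Psi_j(N).
\]
Multiply by $\lambda^{j+\beta+1/2}$ and integrate over the windows. After an integration by parts, the last two terms give $-(0.10675+2j)\ww{\lambda\av{(\lambda S)^j}}$, because $3p-5-\frac12p(p-1)-2\beta=0.10675$.

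Since $\nabla_{x_i}S=2(x_i-\bar x)$, direct differentiation gives $\cG\Psi_0=N(1)^pP(1)\av V$ and
\[
\cG\Psi_m=N(1)^p\av{m(1+2m)S^{m-1}+\theta mT+V\Lambda},
\]
where
\[
\Lambda=S_{123}^m-\theta\sum_{1\le i<j\le3}S_{ij4}^m+a_2\sum_{i=1}^3S_{i45}^m-a_3S_{456}^m .
\]
Here the Laplacian contributes $m(4+2m)S^{m-1}$, and the second term of \eqref{eq:G} contributes $-3mS^{m-1}+\theta mT$. By \eqref{eq:virial} and Jensen's inequality,
\[
(0.10675+2m)\ww{\lambda\av{(\lambda S)^m}}\le0.19375\Big(\frac{2(1+\beta)}{p-1}\Big)^m\ww\lambda\le0.199\ww\lambda.
\]
We have shown that
\begin{align}
\cG\ww1&=P(1)\ww{\av V}-0.10675\ww\lambda,\label{eq:G0}\\
\cG\ww{\av{(\lambda S)^m}}&\ge\ww{\lambda^m\av{m(1+2m)S^{m-1}+\theta mT+V\Lambda}}-0.199\ww\lambda.\label{eq:Gm}
\end{align}

\emph{Step 2: a lower bound on the term $V\Lambda$.} Let $\mathcal P$ be as in Lemma~\ref{le:cubic}, with $w_i=w(x_i)$ and $h=\mu(w)$. By \eqref{eq:subord},
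\[
\av{V\Lambda}=\int_0^\infty\Big\langle V\Big(P(1)-\int\mathcal P\,\dd_sw\Big)\Big\rangle\mm(\dd s).
\]
We apply Lemma~\ref{le:cubic} with $\chi=e^{-sS/150}$. Since $P(1)=C_0-0.15$, it gives $P(1)-\int\mathcal P\,\dd_sw\ge C_0I_0-I_1-I_2-I_3$, where
\begin{align*}
I_0&=1-\int\bar w^{3+\theta}h^{-\theta}\,\dd_sw,\\
I_1&=0.15(1-e^{-sS})+\int\bar w^2\big[0.0022(h-\bar w)+0.1046(h-\bar w)_+\big]\dd_sw,\\
I_2&=0.207\,e^{-sS/75}\int h(e_1^2-3e_2)\,\dd_sw,\\
I_3&=\frac{a_2sS}{150}\int h^2e_1\,\dd_sw .
\end{align*}
The number $h$ is the average of $w_4$ over $x_4$. By convexity and Lemma~\ref{le:J},
\[
\int\av{VI_1}\mm(\dd s)\le\big\langle V\big(0.15S^m+0.0022(S^m-\bar S^m)+0.1046\cdot0.482\,m\bar S^m\big)\big\rangle\le0.1522\av{VS^m}.
\]
Since $e_1^2-3e_2=\frac12\sum_{i<j}(w_i-w_j)^2$, \eqref{eq:subord} and Lemma~\ref{le:absorb} give
\[
\int\av{VI_2}\mm(\dd s)=0.207\av{VE}\le\theta m\av T.
\]
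By \eqref{eq:subord} and $VS\le\frac38$,
\[
\int\av{VI_3}\mm(\dd s)\le\frac38\cdot\frac{3a_2m}{150}\av{S^{m-1}}\le0.0059\,m\av{S^{m-1}}.
\]
For $I_0$ we put $s=\sigma\lambda$, so that $\lambda^m\mm(\dd s)=\mm(\dd\sigma)$, and we integrate over the windows before integrating over $\sigma$. By Lemma~\ref{le:jensen} and \eqref{eq:nested} with $X=\av V$,
\[
\ww{\av{VI_0}}\ge\big(1-(1+\rho\sigma)^{-\beta}\big)\ww{\av V}.
\]
Finally,
\[
C_0\int_0^\infty\big(1-(1+\rho\sigma)^{-\beta}\big)\mm(\dd\sigma)=C_0\,\rho^m\,\frac{\Gamma(\beta+m)}{\Gamma(\beta)}=0.11561\ldots
\]

\emph{Step 3: conclusion for $\nu=0$.} Insert these bounds in \eqref{eq:Gm}. The terms containing $T$ cancel. By Lemma~\ref{le:three}, the terms containing $S^{m-1}$ and $VS^m$ have a nonnegative sum, because
\[
m(1+2m-0.0059)=0.047027\ldots>0.047014\ldots=0.1522\cdot0.3089 .
\]
Therefore $\cG\ww{\av{(\lambda S)^m}}\ge0.1156\ww{\av V}-0.199\ww\lambda$. Now $0.535\cdot0.1156=0.061846>P(1)$ and $0.535\cdot0.199=0.106465$. Together with \eqref{eq:G0}, this gives
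\begin{equation}\label{eq:strict}
\cG\Phi\le-0.0002\ww\lambda.
\end{equation}

\emph{Step 4: stability.} By \eqref{eq:strict}, it is enough to show that $|\cG_k\Phi-\cG\Phi|\le C\nu_0\ww\lambda$ for an absolute constant $C$.

First, $|V_k-V|\le C\nu_0/S$. Indeed, suppose that $r_{12}$ is the shortest side, so that the other two are comparable to $\sqrt S$. The two terms of $V_k$ that contain $x_{12}$ add up to $\nabla k(x_{12})\cdot(\nabla k(x_{13})-\nabla k(x_{23}))$. The bound follows because $\nu(\log|x|)K(x)$ has Lipschitz constant at most $C\nu_0/S$ on $\{|x|\ge c\sqrt S\}$.

In the second term of \eqref{eq:G}, we symmetrize in $x_1,x_2$ as before. The symmetrized integrand is then multiplied by $1+2\nu(\log r_{12})$. When the gradient falls on $\phi$, this integrand is $O(\lambda W^m)$. When it falls on $S^m$, it is $\lambda^m$ times a constant multiple of $S^{m-1}$ or of \eqref{eq:Tsym}. By \eqref{eq:qbound} and $|\eta_1|^2\le\frac32\max(S_{134},S_{234})$, the latter is $O(S_{134}^{m-1}+S_{234}^{m-1})$. Altogether,
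\[
|\cG_k\Phi-\cG\Phi|\le C\nu_0\ww{\av{(\lambda+S^{-1})W^m}}\le C\nu_0\ww{\lambda\av{W+(\lambda S)^{-1.05}}},
\]
where we used Young's inequality and $21m<1$. By \eqref{eq:virial}, $\ww{\lambda\av W}\le C\ww\lambda$. Since $\mu(w)^3\le\mu(w)^p$, \eqref{eq:subord} and \eqref{eq:nested} with $X=1$ give
\[
\ww{\lambda\av{e^{-\sigma\lambda S}}}\le C(1+\sigma)^{-1-\beta}\ww\lambda.
\]
As $\beta>0.05$, we can integrate this against $\sigma^{0.05}\dd\sigma$. We obtain $\ww{\lambda\av{(\lambda S)^{-1.05}}}\le C\ww\lambda$, which completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:positive}}
By \eqref{eq:virial} with $j=0$ and Jensen's inequality, $\ww{\av{(\lambda S)^m}}\le\ww1$. This gives the bounds on $\Phi$.

Fix $x_1\ne x_2$, and let $\av\cdot$ act only on $x_3,x_4,x_5$. Then
\[
\Phi''(x_1,x_2)=\int\big(p(p-1)-0.535\lambda^m\av\Xi\big)\dd\varpi,\qquad\dd\varpi=\phi(x_1)\phi(x_2)N(1)^\delta\lambda^{\beta+1/2}\dd y\,\dd\lambda,
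\]
where $\Xi=6S_{123}^m-3\theta(S_{134}^m+S_{234}^m)+\theta(1+\theta)S_{345}^m$. Both $S_{134}$ and $S_{234}$ are at least $\frac12r_{34}^2$, and one of them is at least $\frac12\max(r_{13},r_{23})^2\ge\frac14S_{123}$. Also $S_{345}$ is at most the product of the two longest sides of its triangle, so $\av{S_{345}^m}\le\frac32\av{r_{34}^{2m}}$. Since $\frac32\theta(1+\theta)<3\theta2^{-m}$, we get
\[
\av\Xi\le(6-3\theta4^{-m})\av{S^m}\le3.6\av{S^m}.
\]
An integration by parts in $\lambda$ shows that $\lambda(|x_1-y|^2+|x_2-y|^2+\delta\av{|x_3-y|^2})$ has mean $\beta+\frac32$ under the normalization of $\varpi$. So $\lambda\av S$ has mean at most $(\beta+\frac32)/\delta<11$. We conclude by Jensen's inequality, because $0.535\cdot3.6\cdot11^m<2.2<p(p-1)$. \qed

\subsection{Proof of Theorem~\ref{thm:window} part (1)}
Assume $g\ne0$, and let $v$ solve the mollified equation with $v_0=g$.

\emph{Step 1: choice of $k$.} Let $\omega=\pi/(L+a)$, so that $\kappa^2\le\frac14+\omega^2$. Take a smooth $\chi:\R\to[0,1]$ that equals one on $[-L,0]$, vanishes outside $[-L-1,1]$, and has $|\chi'|\le2$. Put
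\[
\nu(\ell)=\omega\tan\Big(\omega\int_{-L/2}^\ell\chi\Big),\qquad\text{so that}\qquad\nu'=\chi(\nu^2+\omega^2).
\]
Then $|\nu|\le\omega\cot(\omega(\frac a2-1))\le(\frac a2-1)^{-1}$. We fix $a$ so large that $\omega\le0.1$ and \eqref{eq:k} holds with the $\nu_0$ of Proposition~\ref{prop:drift}. Normalize $k$ to vanish on the unit sphere. We have $|x|^2(\Delta k+|\nabla k|^2)=-\frac14+\nu^2-\nu'$. This equals $-\frac14-\omega^2$ for $\eps\le|x|\le1$, while $|x|^2R_\eps\le\frac12$ for $|x|\le\eps$. Therefore
\begin{equation}\label{eq:super}
U:=\kappa^2R_\eps+\Delta k+|\nabla k|^2\le\1_{|x|\ge1}.
\end{equation}

\emph{Step 2: the auxiliary field.} Write $-\Delta k=b(|x|)/|x|$, where $b(r)=(\frac12+\nu+\nu')(\log r)/r$. By \eqref{eq:k}, $b$ is positive and decreasing. Hence $k$ is superharmonic, and the Fourier transform $4\pi|\xi|^{-1}\int_0^\infty b(r)\sin(|\xi|r)\dd r$ of $-\Delta k$ is nonnegative. So for $n\ge1$,
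\[
k_n=k*G_{1/n}-k*G_n=\frac12\int_{1/n}^nG_t*(-\Delta k)\,\dd t
\]
is the covariance of a smooth stationary centered Gaussian field $H$. We take $H$ independent of the noise.

We have $|\nabla k*G_t|\le C(\sqrt t+|x|)^{-1}$ and $|\Delta k*G_t|\le C(\sqrt t+|x|)^{-2}$. Thus
\[
d_n(x):=|x|\,|\nabla k_n-\nabla k|+|x|^2|\Delta k_n-\Delta k|
\]
is uniformly bounded and tends to zero for $x\ne0$. With $c_n=-k*G_n(0)$, the same bounds and $k*G_{1/n}\le k$ give
\begin{equation}\label{eq:kn}
e^{k_n(x)-c_n}\le(1+|x|^{-0.6})(1+|x|)^C,\qquad|k_n*G_j(x)-c_n|\le C\log(2+|x|)\quad(j=1,2),
\end{equation}
with an absolute constant $C$. Define the regular measure
\[
M_t(\dd x)=M_t(x)\dd x=\exp\Big(H(x)-\tfrac12k_n(0)-\tfrac{p-1}2c_n\Big)v_t(x)\dd x.
\]
Let $\E_H$ denote the expectation over $H$, and let $\|v\|=\sup_x(1+|x|)^Rv(x)$ for a large absolute constant $R$. We claim that, for every unit cube $Q$ and with absolute constants,
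\begin{align}
\E_H\big[M_t(1)^\delta M_t(x_1)M_t(x_2)\big]&\le C\|v_t\|^p(1+r_{12}^{-0.6})(1+|x_1|+|x_2|)^{-10},\label{eq:upperM}\\
\E_HM_t(Q)^p&\ge c\Big(\int_Qv_t\Big)^p.\label{eq:lowerM}
\end{align}
Let $X=H*G_1(0)$, whose variance is $k_n*G_2(0)$. By the Cameron--Martin formula, the left side of \eqref{eq:upperM} is $e^{k_n(x_{12})-p(p-1)c_n/2}v_t(x_1)v_t(x_2)\E_HY^\delta$, where
\[
Y=\int e^{H(x)-k_n(0)/2+k_n(x-x_1)+k_n(x-x_2)}v_t(x)\dd x.
\]
By H\"older's inequality,
\begin{align*}
\E_HY^\delta&\le(\E_He^{\delta X})^{1-\delta}(\E_HYe^{-(1-\delta)X})^\delta\\
&=e^{\frac12\delta(1-\delta)k_n*G_2(0)}\Big(\int e^{k_n(x-x_1)+k_n(x-x_2)-(1-\delta)k_n*G_1(x)}v_t(x)\dd x\Big)^\delta .
\end{align*}
The constant $c_n$ cancels, because $1+\frac12\delta(1-\delta)+\delta(1+\delta)=\frac12p(p-1)$. So \eqref{eq:upperM} follows from \eqref{eq:kn}. For \eqref{eq:lowerM} we may assume that $Q$ is centered at the origin. Again by H\"older's inequality,
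\[
\E_HM_t(Q)^p\ge\frac{(\E_HM_t(Q)e^{(p-1)X})^p}{(\E_He^{pX})^{p-1}}=e^{-\frac12p(p-1)(k_n*G_2(0)+c_n)}\Big(\int_Qe^{(p-1)k_n*G_1}v_t\Big)^p,
\]
and we apply \eqref{eq:kn}.

\emph{Step 3: It\^o's formula.} Let $\Psi(M)$ be the integrand of \eqref{eq:Phi} for one fixed window. Given $H$, the drift of $\Psi(M_t)$ is
\[
\frac12\int\Big[\Delta\Psi'+2\nabla H\cdot\nabla\Psi'+(\Delta H+|\nabla H|^2)\Psi'\Big]\dd M_t+\frac{\kappa^2}2\iint R_\eps(x_{12})\Psi''\,\dd M_t^{\otimes2}.
\]
The remaining part is a true martingale, by the moment bounds of Section~\ref{se:solution}. We take expectations and integrate by parts with respect to the Gaussian field $H$, using $\nabla k_n(0)=0$.

The term with $\nabla H$ gives the second term of \eqref{eq:G}, with $k_n$ in place of $k$. The term with $\Delta H$ gives $\frac12\Delta k_n(0)\int\Psi'\dd M+\frac12\iint\Delta k_n\Psi''\dd M^{\otimes2}$. The term with $|\nabla H|^2$ gives $-\frac12\Delta k_n(0)\int\Psi'\dd M+\frac12\iint|\nabla k_n|^2\Psi''\dd M^{\otimes2}$, plus the third term of \eqref{eq:G}. Lemma~\ref{le:dominate} and \eqref{eq:upperM} allow us to integrate over the windows, since $2+2\beta+0.6<3$. We arrive at
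\begin{equation}\label{eq:ito}
\E\Phi(M_t)=\E\Phi(M_0)+\int_0^t\E\Big[\cG_{k_n}\Phi(M_s)+\frac12\iint\big(\kappa^2R_\eps+\Delta k_n+|\nabla k_n|^2\big)(x_{12})\Phi''\,\dd M_s^{\otimes2}\Big]\dd s.
\end{equation}

Now replace $k_n$ by $k$ in the coefficients, keeping $M_s$ unchanged. This changes the expectation inside the time integral by at most
\[
C\,\E\ww{\av{d_n(x_{12})r_{12}^{-1}(\sqrt\lambda+r_{12}^{-1}+r_{13}^{-1})W}}.
\]
By the Cauchy--Schwarz inequality, Lemma~\ref{le:dominate} with $f=d_n^2$ and $f=1$, and \eqref{eq:upperM}, this tends to zero as $n\to\infty$. Here $\eps$ is fixed, and the convergence is locally uniform in $s$. After the replacement, Propositions~\ref{prop:drift} and~\ref{prop:positive}, together with \eqref{eq:super} and homogeneity, give
\[
\cG_k\Phi+\frac12\iint U\Phi''\,\dd M^{\otimes2}\le\frac12\iint\Phi''\,\dd M^{\otimes2}=\frac{p(p-1)}2\Phi\le2\Phi.
\]
By Lemma~\ref{le:dominate} with $f(x)=|x|^2$ and \eqref{eq:upperM}, $\E\Phi(M_0)\le C\|g\|^p$. Gronwall's inequality now yields $\limsup_n\E\Phi(M_t)\le C\|g\|^pe^{2t}$.

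\emph{Step 4: conclusion.} For every unit cube $Q$ we have $\Phi(M)\ge0.4\ww1\ge cM(Q)^p$. By \eqref{eq:lowerM},
\[
\E\Big(\int_Qv_t\Big)^p\le C\|g\|^pe^{2t},
\]
where $C$ does not depend on $Q$, $t$, $\eps$ or $\kappa$. Let $1\le q<p$, and define $\gamma\in(0,1]$ by $1/q=\gamma+(1-\gamma)/p$. Interpolating between $L^1$ and $L^p$, and summing over a partition of $\R^3$ into unit cubes, we obtain
\[
\|Z_t(g)\|_q\le Ce^{2t/p}\sum_Q\Big(\int_QG_t*g\Big)^\gamma\le C(1+t)^{3/2}e^{2t/p}\le Ce^t .
\]
Since $Z_t(g)$ has the law of $u_t^\eps(g)$, this is \eqref{eq:moment}. \qed

\end{document}
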